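\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm,a4wide,hyperref}
\renewcommand{\div}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\R}{\mathbb{R}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lemme}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\title[On the instability of the spherical droplet]{On the instability of the spherical droplet in Stokes flow: tail, entrainment and tori}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
This paper concerns the long time behaviour of the transport-Stokes system near the falling ball of Hadamard and Rybczynski. In the first part we prove that every smooth droplet which is close to a ball, and is not a ball, is unstable. No symmetry or genericity is assumed. After a time logarithmic in the size of the perturbation, the droplet sheds a tail, swallows ambient fluid along its axis and ceases to be star-shaped. Later it reaches a fixed Wasserstein distance from all the translates of the ball. This happens although the $L^1$ distance to the translates of the ball has no exponential growth. In the second part we construct travelling waves which are solid tori and which converge to the ball.
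\end{abstract}
\maketitle

\section{Introduction}
We consider a droplet falling under gravity in a viscous fluid, when the viscosity is uniform and both inertia and surface tension are absent. The motion is governed by the transport-Stokes system
\begin{equation}\label{TS}
\left\{
\begin{array}{rcll}
\partial_t\rho+\div(\rho u)&=&0,&\text{on }\R^+\times\R^3,\\
-\Delta u+\nabla p&=&-\rho e_3,&\text{on }\R^+\times\R^3,\\
\div u&=&0,&\text{on }\R^+\times\R^3,\\
\rho(0,\cdot)&=&\rho_0,&\text{on }\R^3,
\end{array}
\right.
\end{equation}
where $\rho$ is the excess density and the velocity $u$ vanishes at infinity. H\"ofer \cite{Hofer} and Mecherbet \cite{Me19} derived \eqref{TS} as the mean-field limit of a cloud of sedimenting particles. Its global well-posedness for bounded densities is proved in \cite{Me21}, see also \cite{MS}. A droplet is a solution of the form $\rho_t=1_{B_t}$. The basic example is due to Hadamard \cite{Had} and Rybczynski \cite{Ryb}: the unit ball falls without deformation at the velocity $v^*=-\frac4{15}e_3$.

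In experiments and particle simulations a spherical cloud does not survive. It leaks into a vertical tail and slowly turns into a torus \cite{NB,MNG}. Kojima, Hinch and Acrivos \cite{KHA} carried out a formal linear analysis of axisymmetric perturbations by means of Legendre expansions. The computations of Koh and Leal \cite{KL} and of Pozrikidis \cite{Poz} show a tail or a cavity at the rear of the droplet, depending on the initial shape. On the rigorous side, \cite{Me21} derives an equation for the surface of an axisymmetric star-shaped droplet, and solves it locally in time for general data and globally for the ball. Bonnivard and Mecherbet \cite{BM} observe that two balls of different radii drift apart, which is a form of instability without any change of shape. For perturbations of the shape they give numerical evidence of instability. To our knowledge no nonlinear instability of the shape has been proved, and no non-spherical travelling droplet has been constructed for \eqref{TS}.

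Two neighbouring problems are better understood. For horizontally periodic interfaces in two dimensions, growth of the length or of the curvature is obtained in \cite{GGHSY} from the monotonicity of the potential energy. For Hill's vortex in the Euler equations, Moffatt and Moore \cite{MM} predicted the formation of a spike, and Choi and Jeong \cite{CJ} constructed perturbations with a growing tail. Their proof rests on a variational stability theorem, which has no known counterpart for \eqref{TS}.

In this paper we show that the ball is unstable under \emph{every} small smooth change of shape, and we describe the instability. Each such perturbation produces both a tail and an intrusion of ambient fluid. We then show that the ball is a limit of toroidal travelling waves.

\section{Statement of the main results}
Let $B$ be the open unit ball and $S=\partial B$. We write $x=R\omega$ with $R=|x|$ and $\omega\in S$, and we set $r=(x_1^2+x_2^2)^{1/2}$, $z=x_3$. Since the droplet moves downwards, its rear pole is $N=e_3$. Let $\mathcal P$ be the set of densities $0\le\rho\le1$ with $\int\rho=|B|$ and finite first moment. The normalization of the mass is harmless, because $\rho(t/\lambda,\lambda x)$ solves \eqref{TS} whenever $\rho$ does. For $\rho\in\mathcal P$ we set
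$$d(\rho)=\min_{c\in\R^3}\|\rho-1_{B(c,1)}\|_{L^1},$$
and we call a minimizer an \emph{optimal centre}. We denote by $W_1$ the first Wasserstein distance. A \emph{particle} is a trajectory of $u$. By incompressibility, a set of particles has a volume which does not depend on time.

\subsection{Instability of the spherical droplet}
\begin{thm}\label{main}
There are absolute constants $C_0,\delta_0>0$, and for each $\alpha\in(0,1)$ there is $\nu>0$, with the following property. Let $\theta>0$ and $\Lambda\ge C_0$, and let $\varepsilon>0$ be small enough in terms of $\alpha,\theta,\Lambda$. Let
$$B_0=\{R\omega:\ 0\le R<1+f_0(\omega)\},\qquad \|f_0\|_{C^{2,\alpha}(S)}\le\varepsilon,\qquad |B_0|=|B|,$$
and assume that $B_0$ is not a ball. Set $m=d(1_{B_0})$ and $\ell=\log(1/m)$. Then there is a curve $c(t)$ such that $\tilde B_t=B_t-c(t)$ satisfies
$$|\tilde B_t\triangle B|+|\dot c(t)-v^*|\le m^{1-\theta}\qquad\text{for }0\le t\le\Lambda\ell,$$
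and the following holds, positions in {\rm(i)--(iii)} being measured from $c(t)$.
\begin{enumerate}
\item[(i)] \emph{Latency.} For $t\le\frac{15}4\ell$ we have $B(0,1-m^\nu)\subset\tilde B_t\subset B(0,1+m^\nu)$.
\item[(ii)] \emph{Tail.} A set of particles of the droplet, of volume at least $m^{1+\theta}$, lies in $\{r\le2m^\nu,\ z\ge t/4\}$ for all $t\in[C_0\ell,\Lambda\ell]$.
\item[(iii)] \emph{Entrainment.} A set of particles of the ambient fluid, of volume at least $m^{1+\theta}$, descends from the rear pole along the axis. Each of them passes within $2m^\nu$ of the centre before time $C_0\ell$.
\item[(iv)] \emph{Overturning.} At some time $t\le C_0\ell$, the set $B_t$ is not star-shaped with respect to any point.
\item[(v)] \emph{Orbital instability.} At some time $t\le m^{-1-\theta}$,
$$\inf_{c\in\R^3}W_1(1_{B_t},1_{B(c,1)})\ge\delta_0 .$$
\end{enumerate}
\end{thm}

\begin{rem}
The regularity of $f_0$ is used only to obtain the inclusions \eqref{H} below. The theorem holds for any set of volume $|B|$ which satisfies \eqref{H} with $m>0$ small, with $\nu$ depending on the exponent $\eta$ that appears there.
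\end{rem}

The surface evolution model of \cite{Me21} represents an axisymmetric droplet by a positive radius function about a reference point, whose motion may be chosen freely. Such a droplet is star-shaped. Hence (iv) settles the question of the global validity of this model near the sphere.
\begin{coro}
Among the axisymmetric droplets which are close to $B$ in $C^{2,\alpha}$, balls are the only ones for which the spherical parametrization of \cite{Me21} persists for all time. For all the others it breaks down in finite time, whatever the motion of the reference point.
\end{coro}

\subsection{Absence of exponential growth in $L^1$}
The next result is the first step in the proof of Theorem \ref{main}. It requires no regularity.
\begin{thm}\label{subexp}
For every $\theta>0$ there are $C_\theta\ge1$ and $m_\theta>0$ such that, for all $\rho_0\in\mathcal P$,
$$C_\theta^{-1}e^{-\theta t}d(\rho_0)\le d(\rho_t)\le C_\theta e^{\theta t}d(\rho_0)\qquad\text{as long as }C_\theta e^{\theta t}d(\rho_0)\le m_\theta .$$
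\end{thm}
This does not conflict with the exponential growth seen numerically in \cite{BM}. The height of a perturbation can grow exponentially while its volume does not, because the flow squeezes it onto the rear pole.

The proof of Theorem \ref{main} runs as follows. We show that the linearized evolution decays exponentially in a norm which ignores the rear pole. On the other hand \eqref{TS} is reversible, and this gives the lower bound in Theorem \ref{subexp}: the perturbation cannot disappear. It must therefore gather at the rear pole. By conservation of volume, one half of it is droplet lying outside the sphere, and the other half is ambient fluid lying inside. The rear pole is a saddle point, and it sends the two halves in opposite directions.

\subsection{Toroidal travelling waves}
\begin{thm}\label{tori}
For every small $\delta>0$ there are an open set $\Omega_\delta\subset B(0,2)$ and a vertical vector $v^*_\delta$ such that $1_{\Omega_\delta+tv^*_\delta}$ solves \eqref{TS}. The set $\Omega_\delta$ is a solid torus, obtained by rotating about the vertical axis a $C^1$ Jordan domain whose closure lies in $\{r>0\}$. As $\delta\to0$, we have $|\Omega_\delta\triangle B|\to0$ and $v_\delta^*\to v^*$.
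\end{thm}
These waves are the analogues of Norbury's rings near Hill's vortex \cite{Nor}. After a dilation they belong to $\mathcal P$. They show that, in Theorem \ref{main}, closeness in $C^{2,\alpha}$ cannot be replaced by closeness in $L^1$ or in $W_1$.

\begin{rem}
We do not prove that a perturbed ball converges to a torus. Nor do we decide whether $d(\rho_t)$ stays small for all time.
\end{rem}

\section{On the linearized model}
\subsection{Reminder on the Hadamard--Rybczynski flow}
The velocity is $u=K*\rho$, where
$$K(x)=-\frac1{8\pi}\Big(\frac{e_3}{|x|}+\frac{x_3\,x}{|x|^3}\Big).$$
By \cite[Theorem 2.1 and Remark 2.2]{Me21}, each $\rho_0\in\mathcal P$ generates a unique global solution. The velocity is bounded in $C^{1,1/2}(\R^3)$, and $\rho_t\in\mathcal P$ is the image of $\rho_0$ under its measure preserving flow. Splitting the convolution at the distance $\|\sigma\|_{L^1}^{1/3}$ gives
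\begin{equation}\label{Linf}
\|K*\sigma\|_\infty\le C\|\sigma\|_{L^1}^{2/3}\qquad\text{if }|\sigma|\le1 .
\end{equation}
If $J$ is the reflection $x_3\mapsto-x_3$, then $K(Jx)=-JK(x)$. Hence the system is \emph{reversible}: if $\rho$ is a solution on $[0,t]$, so is $(s,x)\mapsto\rho_{t-s}(Jx)$.

Set $k=1/15$ and $V(\omega)=e_3-\omega_3\omega$. In the frame of the falling ball, the velocity $U=K*1_B-v^*$ is given by the classical formulas \cite{Had,Ryb}
\begin{gather}
U=a(R)\,\omega_3\,\omega+b(R)V(\omega),\qquad b=a+\tfrac12Ra',\label{Usph}\\
a(R)=k(R^2-1)\ \text{ for }R\le1,\qquad a(R)=\frac4{15}-\frac1{3R}+\frac1{15R^3}\ \text{ for }R\ge1.\notag
\end{gather}
The function $a$ is $C^{1,1}$ and increasing, with $a(1)=0$, $a'(1)=2k$ and $a(\infty)=4/15$. Setting $q=a'/(2R)$, which is positive and bounded, we also have
\begin{equation}\label{Ucyl}
(U_1,U_2)=-q(R)\,z\,(x_1,x_2),\qquad U_3=a(R)+q(R)r^2 .
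\end{equation}
The function $\Psi=r^2a(R)$ satisfies $U\cdot\nabla\Psi=0$. On $S$ we have $U=kV$. We denote by $\Theta_t$ the flow of $kV$ on $S$, and by $\vartheta$ the angle between $\omega$ and $N$. Along $\Theta_t$ we have $\dot\vartheta=-k\sin\vartheta$. The weight $\varpi(\omega)=(\tan\frac\vartheta2)^{1/4}$ therefore satisfies
\begin{equation}\label{weight}
\varpi(\Theta_t\omega)=e^{-kt/4}\varpi(\omega).
\end{equation}

\subsection{The equation of the perturbation}\label{frame}
Let $\chi(y)=\frac3{4\pi}\,y/\max(1,|y|)$. Given a solution in $\mathcal P$ and a point $c(0)$, we define $c(t)$ and $\sigma_t$ by
\begin{equation}\label{modul}
\sigma_t=\rho_t(c(t)+\cdot)-1_B,\qquad \dot c=v^*+\int\chi\,\sigma_t .
\end{equation}
The right-hand side of this differential equation is bounded and Lipschitz in $c$, so $c$ is globally defined. Note that $\int\sigma_t=0$. In the frame of $c(t)$ the velocity is $U+w$, where
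$$w=K*\sigma_t-\int\chi\,\sigma_t,\qquad\|w\|_\infty\le C\|\sigma_t\|_{L^1}^{2/3}.$$
Let $X_{t,\tau}$ be the flow of $U+w$ from time $\tau$ to time $t$. The normal component of $U+w$ on $S$ is
$$g(t)=\int_{\R^3}G(y)\,\sigma_t(y)\,dy,\qquad\text{where}\quad G(y)(x)=\big(K(x-y)-\chi(y)\big)\cdot x,\quad x\in S .$$
We write $\|\cdot\|_*$ for the norm of $L^{5/4}(S)$. By Lemma \ref{kernel}, for all $y,y'\in\R^3$,
\begin{equation}\label{G}
\|G(y)\|_*\le C,\qquad\|G(y)-G(y')\|_*\le C|y-y'|^{1/2},\qquad\int_SG(y)\,dS=0 .
\end{equation}
In particular $g(t)$ has zero mean and $\|g(t)\|_*\le C\|\sigma_t\|_{L^1}$.

\begin{lemme}
The following identity between measures holds:
\begin{equation}\label{rep}
\sigma_t=X_{t,0}\#\sigma_0+\int_0^tX_{t,\tau}\#\big(g(\tau)\,dS\big)\,d\tau .
\end{equation}
Consequently
\begin{equation}\label{gron}
\|\sigma_t\|_{L^1}\le\|\sigma_0\|_{L^1}+C\int_0^t\|g(\tau)\|_*\,d\tau,\qquad\|\sigma_t\|_{L^1}\le e^{Ct}\|\sigma_0\|_{L^1}.
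\end{equation}
\end{lemme}
\begin{proof}
For $\zeta\in C^1_c(\R^3)$, the function $\zeta_\tau=\zeta\circ X_{t,\tau}$ is transported by $U+w$. Hence $\frac d{d\tau}\int_B\zeta_\tau=-\int_Sg(\tau)\zeta_\tau\,dS$, while $\int(1_B+\sigma_\tau)\zeta_\tau$ does not depend on $\tau$. Subtracting and integrating in $\tau$ gives \eqref{rep}. Then \eqref{gron} follows from Gronwall's inequality.
\end{proof}

Let $\mathcal X$ be the complex space $L^1(S,\varpi\,dS)$. Since $\varpi\in L^5(S)$, it contains $L^{5/4}(S)$. Define $T_t$ by $(T_tf)\,dS=\Theta_t\#(f\,dS)$. This is a strongly continuous semigroup on $\mathcal X$, and $\|T_t\|=e^{-kt/4}$ by \eqref{weight}. We denote its generator by $A$. We also set
$$\mathcal Gf=\int_S\big(G(y)-G(N)\big)f(y)\,dS(y).$$
By \eqref{G}, the map $y\mapsto(G(y)-G(N))/\varpi(y)$, extended by $0$ at both poles, is continuous from $S$ to $L^{5/4}(S)$. Its range is compact, so $\mathcal G:\mathcal X\to L^{5/4}(S)$ is a compact operator. The linearized operator is $L=A+\mathcal G$.

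We integrate $G$ against \eqref{rep} and use that $\sigma_0$ and $g(\tau)$ have zero integral. This gives the exact equation
\begin{equation}\label{volt}
g(t)=\mathcal G\int_0^tT_{t-\tau}g(\tau)\,d\tau+F(t),
\end{equation}
where
\begin{multline}\label{F}
F(t)=\int\big(G(X_{t,0}y)-G(N)\big)\sigma_0(y)\,dy\\
+\int_0^t\!\int_S\big(G(X_{t,\tau}y)-G(\Theta_{t-\tau}y)\big)g(\tau,y)\,dS(y)\,d\tau .
\end{multline}

\subsection{Decay away from the rear pole}
Fix $j\in\mathbb Z$. Let $Y_n$, $n\ge|j|$, be the orthonormal spherical harmonics of degree $n$ and azimuthal order $j$, and let $s_n=\big(\frac{n^2-j^2}{4n^2-1}\big)^{1/2}$. For a function $\zeta$ on $S$ we set $G^*\zeta(y)=\int_SG(y)\zeta\,dS$. The computation in Appendix \ref{appA} gives, for $n\ge n_0=\max(2,|j|)$,
\begin{equation}\label{three}
kV\cdot\nabla Y_n+G^*Y_n=c_n^-Y_{n-1}-c_n^+Y_{n+1}\qquad\text{on }S,
\end{equation}
with
$$c_n^-=(n+1)s_n\Big(\frac1{15}-\frac1{4n^2-1}\Big),\qquad c_n^+=n\,s_{n+1}\Big(\frac1{15}+\frac1{(2n+1)(2n+3)}\Big).$$
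Three-term relations of this kind appear in the formal analyses \cite{KHA,MM}. What matters here is that $c_{n_0}^-=0$ and that all the other coefficients are positive. The recurrence is then skew-symmetric after a rescaling, which yields the following lemma.

\begin{lemme}\label{rec}
Let $\Re\lambda\ge0$, and let $(\mu_n)_{n\ge n_0}$ solve
\begin{equation}\label{recu}
\lambda\mu_n=c_n^-\mu_{n-1}-c_n^+\mu_{n+1},\qquad n\ge n_0 .
\end{equation}
If $\mu_n=O(n)$ and $\mu_{n+1}-\mu_n=o(\sqrt n)$, then $\mu_n=0$ for all $n\ge n_0$.
\end{lemme}
\begin{proof}
We have $c_n^-=\frac k2(n+1)(1+O(n^{-2}))$ and $c_n^+=\frac k2n(1+O(n^{-2}))$. Define $\beta_{n_0}=1$ and
$$\frac{\beta_{n+1}}{\beta_n}=\Big(\frac{c_n^+}{c_{n+1}^-}\Big)^{1/2}=1-\frac1n+O(n^{-2}),\qquad\alpha_n=(c_n^+c_{n+1}^-)^{1/2}=\frac k2(n+1)+O(n^{-1}),$$
with $\alpha_{n_0-1}=0$. Then $\beta_n$ is comparable to $1/n$, and $x_n=\beta_n\mu_n$ satisfies
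\begin{equation}\label{jac}
\lambda x_n=\alpha_{n-1}x_{n-1}-\alpha_nx_{n+1},\qquad x_{n+1}-x_n=o(n^{-1/2}).
\end{equation}
Multiplying by $\bar x_n$ and summing, we get
$$\Re\lambda\sum_{i=n_0}^n|x_i|^2+\frac{\alpha_n}4|x_{n+1}+x_n|^2=\frac{\alpha_n}4|x_{n+1}-x_n|^2\longrightarrow0 .$$
If $\Re\lambda>0$, this proves the lemma. If $\Re\lambda=0$, it shows that $x_n=o(n^{-1/2})$.

In the latter case we use the classical Tur\'an-type quantity
$$D_n=\alpha_n^2\big(|x_n|^2+|x_{n+1}|^2\big)+\alpha_n\Re(\lambda x_n\bar x_{n+1}),$$
which is $o(n)$. Multiply the recurrence in \eqref{jac} by $\alpha_n\bar x_{n+1}+\alpha_{n-1}\bar x_{n-1}$ and take real parts. Since $\bar\lambda=-\lambda$, we obtain
$$D_n-D_{n-1}=(\alpha_n^2-\alpha_{n-1}^2)|x_n|^2 .$$
Suppose that $(x_n)$ is not zero. Then two consecutive terms never vanish together. For large $n$, the sequence $D_n=(1+O(1/n))\,\alpha_n^2(|x_n|^2+|x_{n+1}|^2)$ is thus positive and nondecreasing, and
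$$D_{n+1}-D_{n-1}=\Big(\frac2n+O(n^{-2})\Big)D_n\ge\Big(\frac2n-\frac C{n^2}\Big)D_{n-1}.$$
It follows that $\liminf D_n/n>0$, which is a contradiction.
\end{proof}

\begin{prop}\label{decay}
There are $C,\kappa>0$ such that $\|e^{tL}\|_{\mathcal X\to\mathcal X}\le Ce^{-\kappa t}$ for all $t\ge0$.
\end{prop}
\begin{proof}
We use two facts from \cite[Corollary IV.2.11 and Proposition IV.2.12]{EN}. First, a compact perturbation of the generator does not change the essential growth bound of a semigroup. Second, the growth bound is the maximum of the essential growth bound and of the spectral bound, and in each closed half-plane strictly to the right of the former the spectrum consists of finitely many eigenvalues. The essential growth bound of $e^{tL}$ is thus at most $-k/4$. It suffices to show that $Lf=\lambda f$ with $\Re\lambda\ge0$ implies $f=0$.

For such an $f$ we have $f=\int_0^\infty e^{-\lambda t}T_t\mathcal Gf\,dt$, and $\mathcal Gf$ has zero mean. Define a distribution $\mu$ on $S$ by
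$$\langle\mu,\zeta\rangle=\int_Sf\,(\zeta-\zeta(N))\,dS .$$
This makes sense because $|\zeta-\zeta(N)|\le C\varpi$. An integration by parts in $t$, together with $V(N)=0$, gives
\begin{equation}\label{weak}
\lambda\langle\mu,\zeta\rangle=\langle\mu,\,kV\cdot\nabla\zeta+G^*\zeta\rangle .
\end{equation}
Fix $j$ and let $\mu_n=\langle\mu,Y_n\rangle$. By \eqref{three}, these numbers solve \eqref{recu}. We check the two other hypotheses of Lemma \ref{rec}.

The bounds $|Y_n|\le Cn^{1/2}$ and $|\nabla Y_n|\le Cn^{3/2}$ give $|Y_n-Y_n(N)|\le Cn^{3/4}\varpi$. Hence $\mu_n=O(n^{3/4})$. Dividing \eqref{recu} by $n$, we deduce that
$$\mu_{n+1}-\mu_{n-1}=O(n^{-1/4}).$$
Next, $(1-\omega_3)f$ belongs to $L^1(S)$, while $n^{-1/2}Y_n$ is uniformly bounded and tends to $0$ in $L^2(S)$. Therefore $\langle\mu,(1-\omega_3)Y_n\rangle=o(\sqrt n)$. By \eqref{mult} and $s_n=\frac12+O(n^{-2})$, this means that
$$\mu_{n+1}-2\mu_n+\mu_{n-1}=o(\sqrt n).$$
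Adding the last two displays gives $\mu_{n+1}-\mu_n=o(\sqrt n)$.

By Lemma \ref{rec}, $\mu$ vanishes on all the harmonics of degree at least $2$. It vanishes on constants by definition. Finally take $\zeta=\omega_i$ in \eqref{weak}. By Appendix \ref{appA}, $kV\cdot\nabla\omega_i+G^*\omega_i$ equals $-\omega_i$ plus harmonics of degrees $0$ and $2$. Hence $(\lambda+1)\langle\mu,\omega_i\rangle=0$. We conclude that $\mu=0$, and so $f=0$.
\end{proof}

\begin{coro}
The functions $g$ and $F$ in \eqref{volt} satisfy
\begin{equation}\label{res}
\|g(t)\|_*\le\|F(t)\|_*+C\int_0^te^{-\kappa(t-\tau)}\|F(\tau)\|_*\,d\tau .
\end{equation}
\end{coro}
\begin{proof}
The function $f(t)=\int_0^tT_{t-\tau}g(\tau)\,d\tau$ is the mild solution of $\dot f=Af+\mathcal Gf+F$ with $f(0)=0$. Thus $f(t)=\int_0^te^{(t-\tau)L}F(\tau)\,d\tau$, and $g=\mathcal Gf+F$.
\end{proof}

\subsection{Proof of Theorem \ref{subexp}}
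Fix $\tau_0\ge1$ and let $m_0=\|\sigma_0\|_{L^1}$, the point $c(0)$ being arbitrary. By \eqref{gron}, we have $\|w\|_\infty\le C(\tau_0)m_0^{2/3}$ and $\|g\|_*\le C(\tau_0)m_0$ on $[0,\tau_0]$. Since $U$ is Lipschitz,
$$|X_{t,\tau}y-\Theta_{t-\tau}y|\le C(\tau_0)m_0^{2/3}\qquad\text{for }y\in S,\ 0\le\tau\le t\le\tau_0 .$$
Then \eqref{G} and \eqref{F} give $\|F(t)\|_*\le Cm_0+C(\tau_0)m_0^{4/3}$. By \eqref{res} and \eqref{gron}, there is $C_1$ \emph{independent of} $\tau_0$ such that
$$\|\sigma_t\|_{L^1}\le(1+C_1t)\,m_0\qquad\text{on }[0,\tau_0],$$
provided that $m_0$ is below a threshold depending on $\tau_0$.

Choose $\tau_0$ with $1+C_1\tau_0\le e^{\theta\tau_0}$. Call $m_\theta$ the corresponding threshold and set $C_\theta=e^{\theta\tau_0}$. Iterating, we obtain
\begin{equation}\label{upper}
\|\sigma_t\|_{L^1}\le C_\theta e^{\theta t}m_0\qquad\text{as long as }C_\theta e^{\theta t}m_0\le m_\theta .
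\end{equation}
Taking for $c(0)$ an optimal centre proves the upper bound. For the lower bound we distinguish two cases. If $C_\theta e^{\theta t}d(\rho_t)\le m_\theta$, we apply the upper bound to the reversed solution and get $d(\rho_0)\le C_\theta e^{\theta t}d(\rho_t)$. Otherwise the same inequality follows from $d(\rho_0)\le m_\theta$.\qed

\section{On the evolution of a perturbed droplet}
This section is devoted to the proof of Theorem \ref{main}. We place the origin at an optimal centre of $B_0$, we take $c(0)=0$ in \eqref{modul}, and we work in the frame of $c(t)$. Thus $\sigma_t=1_{\tilde B_t}-1_B$. By Lemma \ref{thin}, we have $0<m\le C\varepsilon$ and
\begin{equation}\label{H}
B(0,1-h)\subset B_0\subset B(0,1+h),\qquad h=m^{1/2+\eta},
\end{equation}
where $\eta\in(0,\frac1{10}]$ depends only on $\alpha$.

We denote by $o(1)$ any quantity which tends to $0$ with $m$, uniformly in $B_0$ and in $t\in[0,\Lambda\ell]$, for fixed $\eta$ and $\Lambda$. Theorem \ref{subexp} and \eqref{upper} hold with an arbitrarily small rate, and $\frac12+\eta<\frac23$. Hence, on $[0,\Lambda\ell]$,
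\begin{equation}\label{apriori}
\|\sigma_t\|_{L^1}=m^{1+o(1)},\qquad\|g(t)\|_*\le m^{1-o(1)},\qquad\|w(t)\|_\infty\le h .
\end{equation}
Together with \eqref{modul}, this gives the estimate on $|\tilde B_t\triangle B|+|\dot c-v^*|$ in the theorem.

\subsection{Concentration at the rear pole}
Set $t_1=\ell/(4k)=\frac{15}4\ell$, so that $e^{kt_1}=m^{-1/4}$. We write $\hat y=y/|y|$.
\begin{lemme}\label{traj}
If $\big||y|-1\big|\le h$ and $0\le\tau\le t\le t_1$, then $|X_{t,\tau}y-\Theta_{t-\tau}\hat y|\le m^{\eta/2}$.
\end{lemme}
\begin{proof}
Write $X_{t,\tau}y=R\omega$. By \eqref{Usph}, $|\dot R|\le(2k+C/\ell)|R-1|+h$ as long as $|R-1|\le1/\ell$. By Gronwall's inequality and continuity,
$$|R-1|\le Che^{2kt_1}=Cm^\eta\qquad\text{on }[\tau,t_1].$$
Next, $\dot\omega=\frac{b(R)}RV(\omega)+O(h)$, with $b(R)/R=k+O(m^\eta)$. Let $\bar\omega$ solve $\dot{\bar\omega}=\frac{b(R)}RV(\bar\omega)$ with $\bar\omega(\tau)=\hat y$. On $S$ we have
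$$(\omega-\bar\omega)\cdot(V(\omega)-V(\bar\omega))=-\tfrac12(\omega_3+\bar\omega_3)|\omega-\bar\omega|^2\le|\omega-\bar\omega|^2 .$$
Therefore $|\omega-\bar\omega|\le Che^{kt_1}\le Cm^{1/4}$. Finally $\bar\omega(t)=\Theta_{t'}\hat y$ with $|t'-(t-\tau)|\le C\ell m^\eta$, and the lemma follows.
\end{proof}
In particular, a particle which is at distance greater than $m^{\eta/2}$ from $S$ at a time $t\le t_1$ has never met the shell $\{|R-1|\le h\}$. With \eqref{H}, this proves (i) for any $\nu<\eta/2$.

\begin{prop}\label{conc}
There is $\nu\in(0,\eta/2)$, depending only on $\eta$, such that
$$\int_{|x-N|\ge m^\nu}|\sigma_{t_1}|\le m^{1+\nu}.$$
\end{prop}
\begin{proof}
Let
$$P(t)=\int\min\big(1,\varpi(\Theta_t\hat y)\big)|\sigma_0(y)|\,dy\le m .$$
By \eqref{G}, \eqref{F}, \eqref{apriori} and Lemma \ref{traj},
$$\|F(t)\|_*\le CP(t)+m^{1+\eta/4-o(1)}\qquad\text{for }t\le t_1 .$$
We first show that $P(t)$ becomes much smaller than $m$, that is, that most of the initial perturbation has left the front pole. Set $M=m^{-1/4+3\eta/8}$. By \eqref{H}, the part of the support of $\sigma_0$ where $\tan\frac\vartheta2\ge M$ has volume at most $ChM^{-2}=Cm^{1+\eta/4}$. On the remaining part, \eqref{weight} gives $\varpi(\Theta_t\hat y)\le(Me^{-kt})^{1/4}$, which is at most $m^{\eta/32}$ when $t\ge(1-\eta)t_1$. Hence
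$$P(t)\le Cm^{1+\eta/32}\qquad\text{for }(1-\eta)t_1\le t\le t_1 .$$
It now follows from \eqref{res} that $\|g(t)\|_*\le Cm$ on $[0,t_1]$, and that
$$\|g(t)\|_*\le Cm^{1+\eta/32}+Cm\,e^{-\kappa\eta t_1/2}\qquad\text{for }(1-\tfrac\eta2)t_1\le t\le t_1 .$$
Let $\zeta(x)=\min(1,|x-N|^{1/4})$. On $S$ we have $\zeta\le C\min(1,\varpi)$. Using \eqref{rep}, Lemma \ref{traj} and \eqref{weight}, we obtain
$$\int\zeta\,|\sigma_{t_1}|\le CP(t_1)+C\int_0^{t_1}e^{-k(t_1-\tau)/4}\|g(\tau)\|_*\,d\tau+m^{1+\eta/8-o(1)} .$$
Since $t_1$ is a fixed multiple of $\ell$, the right-hand side is at most $m^{1+2\nu}$ for some small $\nu>0$ depending only on $\eta$. We conclude by Chebyshev's inequality.
\end{proof}

\subsection{Formation of the tail and entrainment}
The sets $\tilde B_t\setminus B$ and $B\setminus\tilde B_t$ have the same volume. By Proposition \ref{conc} and the \emph{lower} bound in \eqref{apriori}, each of the two sets
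$$\mathcal T_1=(\tilde B_{t_1}\setminus\bar B)\cap B(N,m^\nu),\qquad\mathcal E_1=(B\setminus\tilde B_{t_1})\cap B(N,m^\nu)$$
has volume $m^{1+o(1)}$. We identify them with the particles which they contain at time $t_1$.

Consider a particle which lies in $B(N,m^\nu)$ at time $t_1$. By \eqref{Ucyl}, we have $\dot r\le-q(R)zr+h$. Hence, as long as $z\ge0$ and $t\le\Lambda\ell$,
\begin{equation}\label{axis}
r\le2m^\nu,\qquad\dot z=a(z)+o(1).
\end{equation}
Let $\gamma>0$ be the minimum of $q/2$ on $[0,2]$, and let $t_2=t_1+\ell/\gamma$. We discard two sets of particles.

Let $Z_1$ be the set of particles from $B(N,m^\nu)$ which remain in the slab $\{\frac12\le z\le\frac32\}$ during $[t_1,t_2]$. They satisfy $\dot r\le-\gamma r+h$, so that $r(t_2)\le Ch$. Therefore
$$|Z_1|\le Ch^2=Cm^{1+2\eta}.$$

Let $Z_2$ be the set of particles which meet the cap $\Gamma=S\cap\{r\le2m^\nu,\ z>0\}$ during $[t_1,t_2]$. It is the image of $[t_1,t_2]\times\Gamma$ under $(\tau,y)\mapsto X_{t_1,\tau}y$. The Jacobian of this map is $|g(\tau,y)|$, because the flow preserves volume. By the area formula and H\"older's inequality,
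$$|Z_2|\le\int_{t_1}^{t_2}\!\int_\Gamma|g|\,dS\,d\tau\le C\ell\,m^{1-o(1)}|\Gamma|^{1/5}\le m^{1+2\nu/5-o(1)} .$$

The sets $\mathcal T=\mathcal T_1\setminus(Z_1\cup Z_2)$ and $\mathcal E=\mathcal E_1\setminus(Z_1\cup Z_2)$ thus still have volume $m^{1+o(1)}$. Their particles leave the slab before time $t_2$, and by \eqref{axis} they do so without meeting $S$.

A particle of $\mathcal T$ starts outside $\bar B$, so it leaves through $z=\frac32$. It then keeps rising by \eqref{axis}. Since $a$ increases to $\frac4{15}>\frac14$, we have $z(t)\ge t/4$ on $[C_0\ell,\Lambda\ell]$ if the absolute constant $C_0$ is large enough. This proves (ii).

A particle of $\mathcal E$ starts inside $B$, so it leaves through $z=\frac12$. On $[0,\frac12]$ we have $a\le-\frac34k$. The particle therefore reaches the plane $z=0$ before time $t_2+15$, with $r\le2m^\nu$. This proves (iii).

\subsection{Loss of star-shapedness}
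We show that some entrained fluid spreads under the front of the droplet, and that no straight line in the ambient fluid joins it to infinity.

\emph{Step 1: the core belongs to the droplet.} Let $\mathcal C=\{\Psi\le-m^{1/2}\}\subset B$. Along trajectories in $\bar B$ we have $|\dot\Psi|\le Ch$. Follow a point of $\mathcal C$ backwards from a time $t\le\Lambda\ell$. It stays in $\{\Psi\le-\frac12m^{1/2}\}$, and this set is contained in $B(0,1-h)\subset B_0$. Hence $\mathcal C\subset\tilde B_t$ for all $t\le\Lambda\ell$.

\emph{Step 2: a particle of $\mathcal E$ reaches $r=\frac12$.} After crossing $z=0$, each particle of $\mathcal E$ reaches $z=-\frac12$ before time $t_3=t_2+30$, with $r=o(1)$. It then enters the cylinder
$$\mathcal Q=\{r\le\tfrac12,\ -\tfrac54\le z\le-\tfrac12\}.$$
By \eqref{Ucyl}, $U_3\le-k/4$ on the top face of $\mathcal Q$, and $U_3\ge a(\frac54)>0$ on the bottom face. The particle can thus leave $\mathcal Q$ only through $r=\frac12$. In $\mathcal Q$ we have $R<\frac32$ and $\dot r\ge\gamma r-h$. A particle which has not reached $r=\frac12$ by time $t_3+\ell/\gamma$ therefore satisfies $r(t_3)\le Ch$. Such particles have volume at most $Ch^2<|\mathcal E|$. Enlarging $C_0$ if necessary, we find a time $t\le C_0\ell$ and a particle of $\mathcal E$ whose position $y$ at time $t$ satisfies $r(y)=\frac12$ and $|y|<\frac32$.

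\emph{Step 3: conclusion.} Let $D=\{z=0,\ r\le\frac12\}$. By Step 1, a particle of the ambient fluid can meet the disc $D$ only within $Cm^{1/4}$ of the origin, and there $\dot z\le-k/2$. Call a point of $E=\R^3\setminus(\tilde B_t\cup D)$ \emph{marked} if its trajectory has met $D$ during $[0,t]$.

The set of marked points is closed in $E$, by compactness. It is also open in $E$. Indeed, the meeting time is neither $0$ (since $D\subset B_0$) nor $t$, and the crossing is transversal and takes place away from the rim of $D$. The point $y$ belongs to $E$ and is marked. Points far from the origin are not marked, since the velocity is bounded.

Suppose that $\tilde B_t$ is star-shaped with respect to $x_*\in\tilde B_t$. Then the ray $\{y+s(y-x_*):s\ge0\}$ does not meet $\tilde B_t$. By connectedness it cannot be contained in $E$. So it meets $D$, at a point $y'$ with $|y'|\le Cm^{1/4}$. The midpoint of $y$ and $y'$ lies on the ray and satisfies $r=\frac14+o(1)$ and $R\le\frac34+o(1)$. It thus belongs to $\mathcal C\subset\tilde B_t$. This contradiction proves (iv).

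\subsection{Orbital instability}
If $\rho\in\mathcal P$, then $\sigma=\rho-1_B$ has the sign of $R-1$. Hence $\int|\sigma|\,|R-1|\le W_1(\rho,1_B)$. Treating the shell $|R-1|\le W_1(\rho,1_B)^{1/2}$ separately, we get
\begin{equation}\label{WL}
\|\rho-1_B\|_{L^1}\le CW_1(\rho,1_B)^{1/2}\qquad\text{if }W_1(\rho,1_B)\le1 .
\end{equation}
Let $t_*=C_0\ell$ and $n\in\mathbb N$. Suppose that for $i=0,\dots,n$ there is $c_i\in\R^3$ such that
$$W_1(\rho_{t_*+i},1_{B(c_i,1)})<\delta_0 .$$
On each interval $[t_*+i,t_*+i+1]$ we use the frame of Section \ref{frame}, restarted from the centre $c_i$. By \eqref{WL} and \eqref{gron}, in this frame $\|\sigma\|_{L^1}\le C\delta_0^{1/2}$ and $\|w\|_\infty\le C\delta_0^{1/3}$. At the end of the interval, the centre of the frame is within $C\delta_0^{1/2}$ of $c_{i+1}$, because the unit balls with these two centres are $C\delta_0^{1/2}$-close in $L^1$.

Fix $z_*\ge1$ with $a(z_*)>\frac14$. By \eqref{Ucyl}, we have $U_3>\frac14$ on $\{z\ge z_*\}$. If the absolute constant $\delta_0$ is small enough, a particle whose height above $c_i$ at time $t_*+i$ is $z\ge z_*$ is therefore at height at least $z+\frac15$ above $c_{i+1}$ at time $t_*+i+1$.

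The point $c_0$ is within distance $2$ of $c(t_*)$. So, by (ii), the particles of $\mathcal T$ are at height at least $z_*$ above $c_0$ at time $t_*$. At time $t_*+n$ they are then at distance at least $1+n/5$ from $c_n$. Testing against the $1$-Lipschitz function $(|x-c_n|-1)_+$ gives
$$\frac n5\,|\mathcal T|<\delta_0 .$$
Since $|\mathcal T|=m^{1+o(1)}$, our assumption fails for some $n\le m^{-1-o(1)}$. This proves (v) and completes the proof of Theorem \ref{main}.\qed

\section{On toroidal travelling waves}
We now prove Theorem \ref{tori}.

\subsection{Reduction to a fixed-point problem}
Let $Q=\bar B(0,2)$. Let $\mathcal Y$ be the space of continuous functions on $Q$ which are axisymmetric and even in $z$, with the uniform norm. For a vector field $v$ we set
$$\mathcal Av(x)=2\int_0^1v_3(sx_1,sx_2,x_3)\,s\,ds .$$
If $v$ is $C^1$, axisymmetric and divergence free, then $\partial_r(r^2\mathcal Av)=2rv_3$ and $\partial_z(r^2\mathcal Av)=-2rv_r$. Hence $r^2\mathcal Av$ is constant along the trajectories of $v$. We have $\mathcal Ae_3=1$ and $\mathcal AU=a(R)=:\varphi_0$. For an axisymmetric measure $\mu$ which is even in $z$, we define
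$$\mathcal H\mu=\mathcal A(K*\mu)-\frac1{4\pi}\int_S\mathcal A(K*\mu)\,dS .$$
Then $\mathcal H1_B=\varphi_0$. There is $C_2$ such that $\|\mathcal H1_\Omega\|_{C^{1,1/2}(Q)}\le C_2$ for all $\Omega\subset Q$. We look for $\varphi\in\mathcal Y$ such that
\begin{equation}\label{fix}
\varphi=\mathcal H1_{\Omega_\delta(\varphi)},\qquad\Omega_\delta(\varphi)=\{x\in Q:\ r^2\varphi(x)<-\delta\}.
\end{equation}
Suppose that $\varphi$ solves \eqref{fix} and that $\Omega_\delta=\Omega_\delta(\varphi)$ is contained in $B(0,\frac32)$. Then $\varphi=\mathcal A(K*1_{\Omega_\delta}-v_\delta^*)$, where $v_\delta^*$ is $e_3$ times the mean of $\mathcal A(K*1_{\Omega_\delta})$ over $S$. The set $\Omega_\delta$ is invariant under the flow of $K*1_{\Omega_\delta}-v_\delta^*$, and so it is a travelling wave.

The relevant linear operator is $\mathcal M\xi=-\frac1{2k}\mathcal H(\xi\,dS)$. By \eqref{Khol}, it maps $\mathcal Y$ boundedly into $C^{1/2}$, so it is compact on $\mathcal Y$.
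\begin{lemme}
The operator $I-\mathcal M$ is invertible on $\mathcal Y$.
\end{lemme}
\begin{proof}
It is enough to prove injectivity. Let $\xi=\mathcal M\xi$ and $f=-\frac1{2k}\xi|_S$. Then $f$ has zero mean, and $\xi=\mathcal Av$ with $v=K*(f\,dS)+\beta e_3$ for some $\beta\in\R$. The field $v$ is continuous and divergence free. Its flux through the polar cap of angle $\vartheta$ equals its flux through the flat disc with the same boundary, which is
$$\pi r^2\xi=-2\pi k\sin^2\vartheta\,f(\vartheta).$$
Integrating by parts in $\vartheta$, we obtain for every smooth axisymmetric $\zeta$
$$\int_S(v\cdot\omega)\,\zeta\,dS+k\int_Sf\,V\cdot\nabla\zeta\,dS=0 .$$
Take $\zeta=Y_n$ with $j=0$ and $n\ge2$. By \eqref{three}, the numbers $\mu_n=\int_SfY_n\,dS$ solve \eqref{recu} with $\lambda=0$. They tend to zero, so they vanish for $n\ge2$ by Lemma \ref{rec}. Moreover $\mu_0=0$, and $\mu_1=0$ because $f$ is even. Thus $f=0$ and $\xi=\mathcal M\xi=0$.
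\end{proof}

\subsection{Shape of the level sets}
For small $s>0$, consider the convex compact subset of $\mathcal Y$
$$\mathcal K_s=\{\varphi\in\mathcal Y:\ \|\varphi-\varphi_0\|_\infty\le s,\ \|\varphi\|_{C^{1,1/2}(Q)}\le C_2+1\}.$$
By interpolation, $\|\varphi-\varphi_0\|_{C^1}\le Cs^{1/3}$ on $\mathcal K_s$.
\begin{lemme}\label{shape}
Let $s$ be small, $0<\delta<k/8$ and $\varphi\in\mathcal K_s$. Then $-\delta$ is a regular value of $r^2\varphi$, and $\Omega_\delta(\varphi)\subset B(0,\frac32)$ is a solid torus in the sense of Theorem \ref{tori}.
\end{lemme}
\begin{proof}
We work in the half-disc $\{(r,z):r>0,\ R\le2\}$. There
$$\nabla(r^2\varphi)=r\,(2\varphi+r\partial_r\varphi,\ r\partial_z\varphi).$$
For $\varphi=\varphi_0$ the vector in parentheses is $2(U_3,-U_r)$. By \eqref{Ucyl}, it vanishes only at the poles $(0,\pm1)$ and at $(2^{-1/2},0)$. For small $s$, the critical points of $r^2\varphi$ are therefore close to one of these three points. There are none near the poles, where $\partial_z\varphi\ne0$. Since $\Psi(2^{-1/2},0)=-k/4$, they all lie in a fixed small disc $\mathcal O$ on which $r^2\varphi<-k/8$.

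It follows that $-\delta$ is a regular value. The set $\{r^2\varphi<-\delta\}$ has compact closure in $\{r>0,\ R<\frac32\}$, and it is bounded by finitely many $C^1$ Jordan curves. Each of its components contains a local minimum, hence meets $\mathcal O$, so the set is connected. A hole would contain a local maximum lying outside $\mathcal O$, so there is no hole.
\end{proof}

\subsection{Proof of Theorem \ref{tori}}
Let $\varphi\in\mathcal K_s$. Since $a'(1)=2k$, we have $\{\varphi<0\}=\{R<1+f(\omega)\}$ with
$$f=-\frac1{2k}(\varphi-\varphi_0)|_S+o(s),$$
uniformly on $\mathcal K_s$ as $s\to0$. Integrating in polar coordinates and using \eqref{Khol}, we get $\|K*(1_{\{\varphi<0\}}-1_B)-K*(f\,dS)\|_\infty\le Cs^{3/2}$. Moreover
$$\{\varphi<0\}\setminus\Omega_\delta(\varphi)\subset\{r\le\delta^{1/4}\}\cup\{-\delta^{1/2}\le\varphi<0\},$$
so this set has volume at most $C\delta^{1/2}$. With \eqref{Linf}, we obtain
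\begin{equation}\label{approx}
\|\mathcal H1_{\Omega_\delta(\varphi)}-\varphi_0-\mathcal M(\varphi-\varphi_0)\|_\infty\le o(s)+C\delta^{1/3}.
\end{equation}

The operator $\mathcal M$ does not take its values in $C^{1,1/2}$, so we regularize it. The formula for $\mathcal M\xi$ defines a $C^{1/2}$ function on all of $\R^3$. Let $\mathcal M_1\xi$ be its convolution with a fixed radial mollifier. Then $\mathcal M_1$ is bounded from $\mathcal Y$ to $C^2(Q)$. If the mollifier is concentrated enough, $I-\mathcal M_1$ is invertible on $\mathcal Y$ and $\|(I-\mathcal M_1)^{-1}\|\,\|\mathcal M-\mathcal M_1\|\le\frac12$. We define
$$\mathcal F\varphi=\varphi_0+(I-\mathcal M_1)^{-1}\big(\mathcal H1_{\Omega_\delta(\varphi)}-\varphi_0-\mathcal M_1(\varphi-\varphi_0)\big).$$
Equivalently,
\begin{equation}\label{Fid}
\mathcal F\varphi=\mathcal H1_{\Omega_\delta(\varphi)}+\mathcal M_1(\mathcal F\varphi-\varphi).
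\end{equation}
Take $s=C_3\delta^{1/3}$, with $C_3$ large and then $\delta$ small. By \eqref{approx},
$$\|\mathcal F\varphi-\varphi_0\|_\infty\le\tfrac s2+o(s)+C\delta^{1/3}\le s .$$
By \eqref{Fid}, $\|\mathcal F\varphi\|_{C^{1,1/2}}\le C_2+Cs\le C_2+1$. Thus $\mathcal F$ maps $\mathcal K_s$ into itself. It is continuous, by \eqref{Linf} and because the level sets $\{r^2\varphi=-\delta\}$ have measure zero.

Schauder's theorem provides a fixed point $\varphi$, which solves \eqref{fix} by \eqref{Fid}. By Lemma \ref{shape}, the travelling wave $\Omega_\delta=\Omega_\delta(\varphi)$ is a solid torus. Finally $|\Omega_\delta\triangle B|\le C\delta^{1/3}$, and $v^*_\delta\to v^*$ by \eqref{Linf}.\qed

\appendix
\section{Summary of formulas on the sphere}\label{appA}
With the usual choice of signs, the recurrence relations for the associated Legendre functions read
\begin{gather}
\omega_3Y_n=s_nY_{n-1}+s_{n+1}Y_{n+1},\label{mult}\\
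V\cdot\nabla Y_n=(n+1)s_nY_{n-1}-n\,s_{n+1}Y_{n+1}.\label{der}
\end{gather}
The single layer operator $\Sigma\zeta(y)=\int_S\frac{\zeta(x)}{4\pi|x-y|}\,dS(x)$ satisfies $\Sigma Y_n=Y_n/(2n+1)$. For $x,y\in S$ we have $(x-y)\cdot x=\frac12|x-y|^2$, and hence
$$K(x-y)\cdot x=-\frac{3x_3-y_3}{16\pi|x-y|}.$$
The contribution of $K$ to $G^*Y_n$ on $S$ is therefore
\begin{equation}\label{single}
-\frac14\big(3\Sigma(\omega_3Y_n)-\omega_3\Sigma Y_n\big)=-\frac{(n+1)s_n}{4n^2-1}Y_{n-1}-\frac{n\,s_{n+1}}{(2n+1)(2n+3)}Y_{n+1}.
\end{equation}
The contribution of $\chi$ to $G^*\zeta(y)$ is $-\frac3{4\pi}\,y\cdot\int_Sx\,\zeta(x)\,dS(x)$. It vanishes if $\zeta$ is a harmonic of degree $n\ge2$, and it equals $-y_i$ if $\zeta=\omega_i$. Adding $k$ times \eqref{der} to \eqref{single} gives \eqref{three}. For $n=1$, the right-hand sides of \eqref{der} and \eqref{single} contain only the degrees $0$ and $2$.

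\section{Proof of technical lemmas}
\begin{lemme}\label{kernel}
The three properties \eqref{G} hold.
\end{lemme}
\begin{proof}
The difference $|K(x)-K(x')|$ is bounded both by $C/\min(|x|,|x'|)$ and by $C|x-x'|/\min(|x|,|x'|)^2$. Taking the geometric mean, we get
\begin{equation}\label{Khol}
|K(x)-K(x')|\le C|x-x'|^{1/2}\big(|x|^{-3/2}+|x'|^{-3/2}\big).
\end{equation}
For $0<s<2$ we have $\sup_{y\in\R^3}\int_S|x-y|^{-s}\,dS(x)<\infty$. Since $\frac32\cdot\frac54<2$, and since $\chi$ is bounded and Lipschitz, the two estimates in \eqref{G} follow. The field $K$ is divergence free and is $O(1/|x|)$. Hence $\int_SG(y)\,dS=0$ for $y\notin S$, and then for all $y$ by continuity.
\end{proof}

\begin{lemme}\label{thin}
Let $B_0$ be as in Theorem \ref{main}, translated so that the origin is an optimal centre. If $\varepsilon$ is small enough, then $0<m\le C\varepsilon$, and \eqref{H} holds with $\eta=\alpha/10$.
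\end{lemme}
\begin{proof}
Before the translation we have $m\le|B_0\triangle B|\le C\varepsilon$. An optimal centre $c$ therefore satisfies $|B(c,1)\triangle B|\le C\varepsilon$, and so $|c|\le C\varepsilon$. By the implicit function theorem, $B_0-c=\{R<1+f(\omega)\}$ with $\|f\|_\infty\le C\varepsilon$ and $\|f\|_{C^{2,\alpha}}\le C$. The volume $m$ is comparable to $\|f\|_{L^1(S)}$, which is positive because $B_0$ is not a ball. The interpolation inequality in dimension two gives
$$\|f\|_\infty\le C\|f\|_{L^1}^{\frac{2+\alpha}{4+\alpha}}\|f\|_{C^{2,\alpha}}^{\frac2{4+\alpha}}\le Cm^{\frac12+\frac\alpha{8+2\alpha}}.$$
Since $\frac\alpha{8+2\alpha}>\frac\alpha{10}$, the right-hand side is smaller than $h$ when $m$ is small.
\end{proof}

\end{document}
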